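# On the Cauchy problem for Lagrangian mean curvature flow with non-isolated singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove short time existence and uniqueness for the Lagrangian mean curvature flow of compact Lagrangians whose singularities are modelled on $C\times\mathbb R^l$, where $C$ is a stable special Lagrangian cone and $l\ge0$ is arbitrary. The singularities persist, and the singular set, which is a free boundary, is smooth for positive time. This confirms a prediction of Joyce. Existence for $l=0$ is due to Behrndt. We also show that the existence theorem fails for every cone that is not stable.

## 1 Introduction

This paper concerns Lagrangian mean curvature flow with singularities along submanifolds of positive dimension. Let $L$ be a compact singular Lagrangian in an almost Calabi–Yau manifold $(M,J,\omega,\Omega)$. We look for Lagrangians $L_t$, with singularities of the same type, whose regular parts $L'_t$ solve the Cauchy problem

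$$\text{normal velocity of }L_t'=J\nabla\theta\quad\text{for }t>0,\qquad L_0=L. \tag{1}$$

Here $\theta$ is the Lagrangian angle. If $M$ is Calabi–Yau, then $J\nabla\theta$ is the mean curvature vector.

Behrndt developed the theory of the heat equation on manifolds with conical singularities in [5], and used it to solve (1) when $L$ has isolated singularities modelled on stable special Lagrangian cones [6, Thm. 5.12]. In his revision of the Thomas–Yau conjecture, Joyce argues that the flow has to be run on Lagrangians with stable singularities. He predicts that the non-isolated singularities $C\times\mathbb R^l$, with $C$ stable, are of this kind, and he asks for a short time existence theorem for each such class [15, §3.6, Principle 3.18]. To our knowledge the results for $l\ge1$ have so far been stationary ones. Rosario-Ortega [18] set up a deformation theory with obstructions, and Collins and Li [8] proved uniqueness of the tangent cone. Recently Ye [23] showed that an exact special Lagrangian close to $C\times\mathbb R^l$ has a $C^{1,\alpha}$ singular set, along which its tangent cones are rotations of the model.

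We solve Joyce's problem for $C\times\mathbb R^l$, for all stable $C$ and all $l$, with no assumption on the Maslov class. Suppose that $L$ is of class $C^{1,\alpha_0}$ in the sense of Definition 2.2.

- If the cones are stable, then (1) has a solution for a short time (Theorem 5.3).
- The solution is unique in the class of Definition 2.3 (Theorem 5.2).
- For $t>0$ the singular set and its tangent cones are smooth in space and time (Theorem 5.4).
- For every cone that is not stable the existence theorem is false, already for $l=0$ (Theorem 5.5).

We do not study what happens at the end of the maximal interval of existence.

The difficulty for $l\ge1$ is a loss of derivatives. If the potential of the flow is of class $C^{2+\alpha}$, then the displacement $a(y,t)$ of the singular set is only $C^{1+\alpha}$. Translating the cones by $a$ puts the term $\omega(a,\partial_ta)$ into the equation, and this has one derivative too many. For $l=0$ the term depends only on $t$ and can be discarded, but for $l\ge1$ it cannot. To overcome this we describe the flow by ambient symplectomorphisms, and we parametrize these by a generating function obtained from Cartan's homotopy formula along a mollification. In this parametrization (1) becomes a smooth equation between Banach spaces. The construction is a geometric form of Bony's paraproduct [7]. The use of paraproducts in place of Nash–Moser iteration goes back to Hörmander [12]; see also Alazard and Shao [1].

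The paper is arranged as follows. In §2 we define Lagrangians with edge singularities and their flows. In §3 we prove maximal Hölder regularity for the heat equation on them. The role of the discrete asymptotics of [5] is played there by ambient 2-jets along the singular set. Related Schauder estimates for singular metrics are in [4, 11]. In §4 we construct the generating functions, and in §5 we prove the four theorems.

## 2 Lagrangian submanifolds with edge singularities

Throughout, $M$ is a Kähler manifold of complex dimension $m$, not necessarily complete, with metric $g$, Kähler form $\omega=g(J\cdot,\cdot)$, and a nowhere vanishing holomorphic $m$-form $\Omega$. The angle $\theta(\Pi)\in\mathbb R/\pi\mathbb Z$ of a Lagrangian plane $\Pi$ is the argument of $\Omega|_\Pi$. A real quadratic form is called *Hermitian* if it is $J$-invariant. Such a form has the same trace on all Lagrangian planes. The letter $c$ denotes positive constants.

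**Definition 2.1.** A *regular special Lagrangian cone* is a non-planar special Lagrangian cone $C\subset\mathbb C^k$, $k\ge3$, whose link $\Sigma$ is a compact, connected, embedded submanifold. Following Joyce [14, Def. 3.6], $C$ is *stable* if every homogeneous harmonic function on $C'=C\setminus\{0\}$ of degree in $(0,2]$ is the restriction of a real linear function or of a Hermitian form. We set $\alpha_C=\min\{1,\nu_C-2\}$, where $\nu_C$ is the least degree greater than $2$ of a nonzero homogeneous harmonic function.

The Harvey–Lawson $T^2$-cone in $\mathbb C^3$ is stable [14], and further examples are given in [17].

A *model* is either $\mathbf C=\mathbb R^m$ or $\mathbf C=C\times\mathbb R^l\subset\mathbb C^k\times\mathbb C^l$, with $C$ regular and $k+l=m$. In the second case we call $\mathbb R^l$ the *edge*. We write $z$ and $y$ for the coordinates on $\mathbb C^k$ and $\mathbb R^l$, $r$ for the distance to the edge, and $\mathbf C'$ for the regular part.

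**Definition 2.2.** A compact set $L\subset M$ is a *Lagrangian with edge singularities of class $C^{1,\alpha}$* if every $p\in L$ has a chart of the following kind. It is a $C^{1,\alpha}$ diffeomorphism $\phi$ from a ball about $0\in\mathbb C^m$ onto a neighbourhood of $p$, such that $\phi(0)=p$, the set $\phi^{-1}(L)$ is the part of a model $\mathbf C$ in that ball, and:

1. $\phi(\mathbf C')$ is Lagrangian;
2. at each point $y$ of the edge, $D\phi(y)\mathbf C$ is the image of $\mathbf C$ under a unitary map.

The singularities are *stable* if all the cones $C$ that occur are stable.

We write $E$ for the singular set, $L'=L\setminus E$, and $\mathbf T_p$ for the tangent cone at $p\in L$. For $p\in E$ put $V_p=T_pE$ and $N_p=(V_p\oplus JV_p)^\perp$. Then $\mathbf T_p=V_p\oplus C_p$ for a cone $C_p\subset N_p$. Since the links are connected, nearby points $x,x'\in L'$ are joined in $L'$ by a path of length at most $c\,d(x,x')$.

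Immersed Lagrangians are covered by replacing $M$ with a thin neighbourhood that maps to $M$ by a local diffeomorphism. For example, let $\zeta$ be an arc in $\mathbb C\setminus\{0\}$ that runs radially into $0$ at both ends. The closure of $\{\zeta(s)\sigma:\sigma\in\Sigma\}$ is then a compact immersed Lagrangian with two singularities modelled on $C$. Products with tori give examples with $l\ge1$, and Proposition 4.2 deforms these in infinitely many directions.

### 2.1 Parabolic Hölder spaces

We use the parabolic distance $d(x,x')+|t-t'|^{1/2}$ and the usual parabolic Hölder spaces $C^\alpha$, $C^{1+\alpha}$, $C^{2+\alpha}$. Thus $u\in C^{1+\alpha}$ if $u,\nabla u\in C^\alpha$ and $u$ is $\frac{1+\alpha}2$-Hölder in $t$. Likewise $u\in C^{2+\alpha}$ if $u,\nabla u\in C^{1+\alpha}$ and $\partial_tu\in C^\alpha$. For $T\le1$ we let $C^\gamma_T$ be the space of $C^\gamma$ functions on $\{t\le T\}$ that vanish for $t\le0$. Then

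$$\|u\|_{C^\gamma_T}\le c\,T^{(\gamma'-\gamma)/2}\|u\|_{C^{\gamma'}_T}\qquad\text{for }\gamma<\gamma'. \tag{2}$$

**Definition 2.3.** Let $L$ be of class $C^{1,\alpha}$. A *flow of class $C^{1+\alpha}$* starting at $L$ is a family of sets $L_t=F_t(L)$, $0\le t\le T$. Here $F_t$ is a family of diffeomorphisms from a neighbourhood of $L$ onto open subsets of $M$, of class $C^{1+\alpha}$ in $(x,t)$, such that $F_0=\mathrm{id}$ and:

1. $L_t'=F_t(L')$ is Lagrangian, and $DF_t(p)\mathbf T_p$ is a unitary image of $\mathbf T_p$ for $p\in E$;
2. for $t>0$ the $L_t'$ form a smooth family of submanifolds that satisfies (1).

We write $E_t=F_t(E)$. The map $F$ is not part of the data.

We need Whitney's extension theorem in its parabolic form. The proof in [19, Ch. VI] applies with parabolic cubes; see also [10, App. B].

**Lemma 2.4.** *Let $Z\subset\mathbb R^n\times\mathbb R$ be closed. For $X\in Z$ let $P_X$ be a polynomial of parabolic degree at most $2$ whose derivatives at $X$ are bounded by $A$. Suppose that*
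$$|\partial_t^iD^j(P_X-P_{X'})(X)|\le A\,d(X,X')^{2+\alpha-j-2i}\qquad\text{for }j+2i\le2.$$
*Then there is $u\in C^{2+\alpha}$, depending linearly on the data, with norm at most $cA$ and with Taylor polynomial $P_X$ at each $X\in Z$.*

The tangent plane of $L$ is discontinuous at $E$, but certain functions of it are Hölder continuous. Consider functions $\Theta(x,t,\Pi)$ of $x\in L$, time, and an $m$-plane $\Pi\subset T_xM$. Let $\|\Theta\|_\alpha$ be the supremum over $\Pi$ of the $C^\alpha$ norms of $\Theta$ and of its first two derivatives in $\Pi$, in fixed local trivializations. We call $\Theta$ *admissible* if, for all $p\in E$ and all $t$, $\Theta(p,t,\cdot)$ is constant on the set of tangent planes of $\mathbf T_p'$. Functions that are defined only near the Lagrangian planes are tacitly cut off.

**Lemma 2.5.** *If $L$ is of class $C^{1,\alpha}$ and $\Theta$ is admissible, then $\Theta|_L(x,t)=\Theta(x,t,T_xL)$ extends from $L'$ to $L$, with $C^\alpha$ norm at most $c\|\Theta\|_\alpha$. In particular the angle of $L$, or of a family satisfying Definition 2.3(1), is of class $C^\alpha$.*

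*Proof.* Pulling back by a chart, we may assume that $L=\mathbf C$ and that $\Theta$ is $C^\alpha$ with values in the $C^1$ functions of $\Pi$, with norm $1$. The estimate in $t$ is immediate. Let $x,x'\in\mathbf C'$ have distance $d$, and let $x_0$ be the edge point nearest to $x$, at distance $r$.

If $d$ is less than a small multiple of $r$, the tangent planes at $x$ and $x'$ differ by at most $cd/r$. The function $\Theta(x_0,t,\cdot)$ takes the same value on both, and it differs from $\Theta(x,t,\cdot)$ by at most $r^\alpha$ in $C^1$. So the values of $\Theta|_L$ differ by at most $d^\alpha+cr^\alpha d/r\le cd^\alpha$. Otherwise both values lie within $cd^\alpha$ of the constant value at $x_0$. $\square$

### 2.2 Potentials

Let $B\subset L$ be the image of a ball of a model under a chart. Suppose that $F_t(B)$ stays in a Darboux ball for $t$ in an interval $I$. Choose a 1-form $\lambda$ there with $\mathrm d\lambda=-\omega$, and a real lift of $\theta$ on $B\times I$. We write $[p,q]$ for the geodesic segment from $p$ to $q$.

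**Lemma 2.6.** *For a flow of class $C^{1+\alpha}$ there is a continuous function $\beta$ on $B\times I$ such that $\mathrm d_x\beta=F_t^*\lambda$ on $B\setminus E$ and, locally uniformly,*

$$\beta(x,t_2)-\beta(x,t_1)=\int_{[F_{t_1}x,\,F_{t_2}x]}\lambda+(t_2-t_1)\,\theta(x,t_1)+O(|t_2-t_1|^{1+\alpha/2}). \tag{3}$$

*Conversely, if $F$ satisfies Definition 2.3 except possibly for condition 2, and such a function exists near every point of $L'\times(0,T]$, then condition 2 holds.*

*Proof.* Equation (1) says that $\lambda+\theta\,\mathrm dt$ is closed on the regular part of the space-time track. Its periods over $B$ vanish, because every loop is homotopic to arbitrarily short loops in one time slice. Let $\beta$ be a primitive. It is uniformly Lipschitz in $x$, so it extends to the edge.

Put $\rho=|t_2-t_1|^{1/2}$. Join $x$ by a path of length at most $c\rho$ to a point $x_1$ at distance at least $\rho/c$ from $E$. Between the times $t_1$ and $t_2$, the map $F_t$ changes by $O(\rho^{1+\alpha})$ and $DF_t$ changes by $O(\rho^\alpha)$. In Darboux coordinates the affine normal plane of $L_{t_1}$ at $F_{t_1}x_1$ is Lagrangian. It meets $L_t$ transversally in a point that moves smoothly with $t$ and stays within $O(\rho^{1+\alpha})$ of $F_{t_1}x_1$.

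Integrate $\lambda+\theta\,\mathrm dt$ along the image of the path at time $t_1$, then along the curve traced by this point, and then back in $L_{t_2}$ along the image of the path. The term $\theta\,\mathrm dt$ contributes $(t_2-t_1)\theta(x,t_1)+O(\rho^{2+\alpha})$. For the integral of $\lambda$, the middle piece may be replaced by a segment, since it lies in a Lagrangian plane. The result differs from the integral in (3) by the symplectic area of a strip of length $O(\rho)$ and width $O(\rho^{1+\alpha})$. This proves (3), which also extends $\beta$ to $t=0$.

For the converse choose Darboux coordinates $(a,b)$ in which $L_t$ is locally a graph over the $a$-plane. We may take $\lambda=b\cdot\mathrm da$. Then $\beta$ is a function $f(a,t)$, and $L_t$ is the graph of $\nabla f(\cdot,t)\in C^{1,\alpha}$. Let $a_i$ be the $a$-coordinate of $F_{t_i}x$. Both the integral in (3) and $f(a_2,t_1)-f(a_1,t_1)$ equal $\nabla f(a_1,t_1)\cdot(a_2-a_1)+O(\rho^{2+2\alpha})$. Hence
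$$f(a_2,t_2)-f(a_2,t_1)=(t_2-t_1)\theta+O(\rho^{2+\alpha}).$$
So $f$ is a $C^{2+\alpha}$ solution of the strictly parabolic equation $\partial_tf=\theta(a,\nabla f,\nabla^2f)$. By Schauder theory it is smooth for $t>0$, and the equation is (1). $\square$

## 3 The heat equation on Lagrangians with edge singularities

### 3.1 The heat equation. I. The model

Let $\mathbf C=C\times\mathbb R^l$ with $C$ stable, and fix $0<\alpha<\alpha_1<\alpha_C$. We write $\Delta$ for the Laplacian of $\mathbf C'$, and $Q_\rho(X)$ for the backward parabolic cylinder in $\mathbf C'\times\mathbb R$ of radius $\rho$ about an edge point $X$.

The function $r^{2-k}+|x|^2+2mt$ is caloric and tends to infinity at the edge and at spatial infinity. Hence bounded solutions on $\mathbf C'$ obey the maximum principle. Let $f$ be bounded and locally Hölder, and let it vanish for $t\le t_0$. Exhausting $\mathbf C'$ by compact domains, we obtain a unique bounded solution of $(\partial_t-\Delta)u=f$ that vanishes for $t\le t_0$. It satisfies $|u|\le(t-t_0)\sup|f|$.

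Choose a complement $\mathfrak h$, in the Hermitian forms on $\mathbb C^k$, of those that vanish on $C$. Let $\mathcal P$ be spanned by $\mathfrak h$, by $t$, by the polynomials in $y$ of degree at most $2$, and by the products of real linear functions of $z$ with affine functions of $y$. This space is invariant under parabolic dilations and under translations in $(y,t)$.

Restriction to $\mathbf C\times\mathbb R$ is injective on $\mathcal P$. Indeed, a nonzero linear function cannot vanish on $C$. Otherwise its Hamiltonian flow would be a translation preserving $C$, and $C$ would be a plane.

**Lemma 3.1.** *If $w$ is caloric on $Q_1(0)$ and $|w|\le1$, then there is $P\in\mathcal P$, with coefficients bounded by $c$, such that $|w-P|\le c\rho^{2+\alpha_1}$ on $Q_\rho(0)$ for all $\rho\le1$.*

*Proof.* The edge has zero capacity, so $w$ is a weak solution on $\mathbf C$. The space $\mathbf C$ is volume doubling, and it satisfies a scale-invariant Poincaré inequality because $\Sigma$ is connected. On such spaces weak solutions satisfy an interior Hölder estimate [20]. Applying this estimate repeatedly to difference quotients in $y$ and $t$, we find that all derivatives $\partial_t^i\partial_y^jw$ are bounded on $Q_{1/2}(0)$.

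Now we use the standard expansion on $C'$; see [16] and [5, §2]. Suppose that $v$ is bounded near the vertex and $\Delta_Cv=O(r^{\mu-2})$, where $\mu>0$ is not the degree of a homogeneous harmonic function. Then $v$ is a sum of homogeneous harmonic functions of degrees in $[0,\mu)$ and a remainder $O(r^\mu)$, all depending linearly and boundedly on the data.

Apply this with $\mu=3/2$ to $h=(\partial_t-\Delta_y)w=\Delta_Cw$, for which $\Delta_Ch$ is bounded. By stability, $h=h_0(y,t)+O(r)$. Then apply it with $\mu=2+\alpha_1$ to $w-h_0r^2/2k$. By stability again,
$$w=w_0+w_1(z)+w_2(z)+O(r^{2+\alpha_1}),$$
where $w_1$ is linear, $w_2\in\mathfrak h$, and the coefficients depend on $(y,t)$. The same argument applies to all $(y,t)$-derivatives of $w$, so the coefficients are smooth with bounded derivatives. Taylor expansion in $(y,t)$ gives $P$. $\square$

**Proposition 3.2.** *There is a linear map $S:C^\alpha_T(\mathbf C)\to C^{2+\alpha}_T(\mathbb C^m)$, bounded independently of $T\le1$, such that $v=Sf$ satisfies*
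$$\partial_tv-\operatorname{tr}_{T\mathbf C}D^2v=f\quad\text{on }\mathbf C',$$
*and $D^2v|_{\mathbb C^k}$ is Hermitian at every point of the edge.*

*Proof.* Assume $\|f\|=1$, and let $u$ be the bounded solution of $(\partial_t-\Delta)u=f$ that vanishes for $t\le0$. We first find its 2-jets along the edge, by a dyadic decomposition in the manner of [22].

Fix an edge point $X=(y_0,t_0)$ and work on $\{t\le t_0\}$. Let $\chi_j$ be a cutoff equal to $1$ on $Q_{2^{-j}}(X)$ and to $0$ outside $Q_{2^{1-j}}(X)$. Let $u_j$ be the bounded solution with right hand side $\chi_j\,(f-f(X))$. Then $|u_j|\le c2^{-j(2+\alpha)}$, and
$$u=f(X)(t-t_0)+u_*+\sum_{j\ge0}(u_j-u_{j+1}).$$
Here $u_*$ is bounded and caloric on $Q_1(X)$, and $u_j-u_{j+1}$ is caloric on $Q_{2^{-j-1}}(X)$.

Lemma 3.1 gives a polynomial $P_j$ for $u_j-u_{j+1}$. On $Q_\rho(X)$ we have
$$|u_j-u_{j+1}-P_j|\le\begin{cases}c\,2^{-j(2+\alpha)}(2^j\rho)^{2+\alpha_1}&\text{if }\rho\le2^{-j-1},\\ c\,2^{-j\alpha}\rho^2&\text{otherwise.}\end{cases}$$
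Summing over $j$ and treating $u_*$ in the same way, we obtain $P_X\in\mathcal P$ with bounded coefficients such that

$$|u-P_X|\le c\rho^{2+\alpha}\quad\text{on }Q_\rho(X),\qquad\rho\le1. \tag{4}$$

By (4), $P_X$ is unique, is linear in $f$, and vanishes if $t_0\le0$. The function $(\partial_t-\Delta)P_X$ is constant. Rescaling (4) and letting $\rho\to0$ shows that this constant is $f(X)$.

If $X$ and $X'$ have distance $\rho$, then (4) gives $|P_X-P_{X'}|\le c\rho^{2+\alpha}$ on a cylinder of radius $\rho$ about one of them. Since restriction is injective on $\mathcal P$, the hypothesis of Lemma 2.4 follows. We also prescribe the zero jet on $\{t\le0\}$, and obtain $U\in C^{2+\alpha}_T(\mathbb C^m)$ with the jets $P_X$.

Consider a small cylinder of radius proportional to $r$ about a point at distance $r\le1$ from the edge, and let $X$ be the nearest edge point. There the scale-invariant $C^{2+\alpha}$ norm of $u-P_X$ is $O(r^{2+\alpha})$, by (4) and the interior Schauder estimate. The same holds for $U-P_X$ by Taylor's theorem, and hence for $u-U$. For $r\ge1$ the interior estimate bounds $u-U$ at unit scale.

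Extend $u-U$ off $\mathbf C'$ by the nearest point projection, with a scale-invariant cutoff to the region $\operatorname{dist}(\cdot,\mathbf C)<\varepsilon r$. The extension lies in $C^{2+\alpha}_T(\mathbb C^m)$ and has zero 2-jet on the edge. Let $v$ be its sum with $U$. As $\mathbf C'$ is minimal, $\operatorname{tr}_{T\mathbf C}D^2v=\Delta u$. $\square$

For $\mathbf C=\mathbb R^m$ the proposition is the classical Schauder estimate.

### 3.2 The heat equation. II. Compact Lagrangians

In this subsection and in §4, $L$ has stable edge singularities of class $C^{1,\alpha_0}$. We fix $\alpha>0$ less than $\alpha_0$ and than every $\alpha_C$ that occurs. Functions and tensors on $M$ are supported in a fixed small compact neighbourhood $M_0$ of $L$.

Composition with a chart does not preserve $C^{2+\alpha}$. We replace it by a version of Alinhac's paracomposition [2].

**Lemma 3.3.** *Let $\psi$ be a diffeomorphism of $\mathbb R^n$ with $D\psi\in C^{\alpha_0}$. There is a linear operator $\mathcal T_\psi$ on $C^{2+\alpha}_T$, bounded independently of $T$, such that*
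$$\partial_t\mathcal T_\psi v-(\partial_tv)\circ\psi\qquad\text{and}\qquad D^2\mathcal T_\psi v-(D^2v\circ\psi)(D\psi,D\psi)$$
*have $C^\alpha_T$ norm $o(1)\|v\|$ as $T\to0$.*

*Proof.* Take a mollifier that is supported in $\{t>0\}$ and reproduces polynomials of parabolic degree $2$. It gives a decomposition $v=\sum_{j\ge0}v_j$, where $v_j=0$ for $t\le0$ and
$$|\partial_t^iD^nv_j|\le c2^{j(2i+n-2-\alpha)}\|v\|.$$
Let $\psi_j$ be an even mollification of $\psi$ at scale $2^{-j}$. Then $|\psi_j-\psi|\le c2^{-j(1+\alpha_0)}$, $|D\psi_j-D\psi|\le c2^{-j\alpha_0}$ and $|D^2\psi_j|\le c2^{j(1-\alpha_0)}$. Put $\mathcal T_\psi v=\sum_jv_j\circ\psi_j$.

The second expression in the statement is the sum of the terms
$$(D^2v_j\circ\psi_j)(D\psi_j,D\psi_j)-(D^2v_j\circ\psi)(D\psi,D\psi)+(Dv_j\circ\psi_j)D^2\psi_j .$$
The $j$th term has supremum at most $c2^{-j(\alpha+\alpha_0)}\|v\|$ and $C^{\alpha_0}$ norm at most $c2^{j(\alpha_0-\alpha)}\|v\|$. By interpolation its $C^\gamma$ norm is at most $c2^{j(2\gamma-\alpha-\alpha_0)}\|v\|$. So the sum converges in $C^\gamma_T$ for $\alpha<\gamma<(\alpha+\alpha_0)/2$, and (2) applies. The first expression is treated in the same way. $\square$

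For $u\in C^{2+\alpha}_T(M)$ let $b(u)$ be the $J$-anti-invariant part of $\nabla^2u|_{N_p}$, $p\in E$. It lies in the space $\mathcal Y_T$ of $C^\alpha_T$ sections over $E$ of the bundle of anti-invariant quadratic forms on $N$.

**Lemma 3.4.** *The map $b:C^{2+\alpha}_T(M)\to\mathcal Y_T$ has a right inverse $R_b$, bounded independently of $T$.*

*Proof.* By a partition of unity we may work in one coordinate chart. Given $B\in\mathcal Y_T$, extend $B_{p,t}$ by zero on $N_p^\perp$. Prescribe the jet $\frac12B_{p,t}(x-p,x-p)$ at $(p,t)$, and the zero jet on $\{t\le0\}$. For $p,p'\in E$ the vector $p-p'$ lies within $c|p-p'|^{1+\alpha_0}$ of $V_{p'}\subset\ker B_{p',t}$. Hence Lemma 2.4 applies. $\square$

Let $\mathcal X_T=\ker b$, and let $W$ be a smooth vector field on $M$. For $u\in\mathcal X_T$ the function $\partial_tu-\operatorname{tr}_\Pi\nabla^2u-Wu$ is admissible. By Lemma 2.5 it defines a bounded operator
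$$\mathcal L:\mathcal X_T\to C^\alpha_T(L),\qquad\mathcal Lu=\partial_tu-\operatorname{tr}_{TL}\nabla^2u-Wu.$$

**Theorem 3.5.** *For small $T>0$ the operator $\mathcal L$ has a bounded right inverse $R$.*

*Proof.* Fix $\delta>0$. About each $p\in L$ choose normal coordinates, unitary at $p$, in which $\mathbf T_p$ is a model $\mathbf C$. Inverting a chart and composing it with a linear automorphism of $\mathbf C$, we obtain a $C^{1,\alpha_0}$ map $\psi$ that carries $L$ to $\mathbf C$ near $p$ and has $D\psi(0)=1$. On a small ball, $D\psi$, $g$ and $J$ are within $\delta$ of their values at $p$. After a cutoff, $\psi$ is a diffeomorphism of $\mathbb C^m$ with $|D\psi-1|\le c\delta$.

Cover $L$ by finitely many open sets $O_i$, each inside one such ball, with no point in more than $2m+1$ of them. Choose $\chi_i,\tilde\chi_i\in C_c^\infty(O_i)$ with $\sum\chi_i=1$ on $L$ and $\tilde\chi_i=1$ on $\operatorname{supp}\chi_i$. Below, $c$ is independent of $\delta$, $T$ and the cover, while $o(1)$ tends to zero with $T$ for a fixed cover. Multiplication by a fixed Hölder function $a$ has norm at most $\sup|a|+o(1)$ on $C^\alpha_T$.

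Given $f$ with $\|f\|=1$, put
$$v_i=S\big((\chi_if)\circ\psi_i^{-1}\big),\qquad u_i=\tilde\chi_i\,\mathcal T_{\psi_i}v_i,\qquad u=\sum_iu_i .$$
Then $\|v_i\|\le c+o(1)$. By Lemma 3.3 and (2), the expressions
$$\partial_tu_i-\tilde\chi_i(\partial_tv_i)\circ\psi_i\qquad\text{and}\qquad\nabla^2u_i-\tilde\chi_i(D^2v_i)\circ\psi_i$$
have $C^\alpha_T$ norm at most $c\delta+o(1)$, and the terms of lower order are $o(1)$.

Along $E\cap O_i$ the space $N_p$ is within $c\delta$ of $\mathbb C^k$, and $D^2v_i|_{\mathbb C^k}$ is Hermitian on the edge. Using the bounded overlap we get $\|b(u)\|\le c\delta+o(1)$. Let $u'=u-R_bb(u)\in\mathcal X_T$, and consider
$$\Theta=\partial_tu'-\operatorname{tr}_\Pi\nabla^2u'-Wu'-\sum_i\tilde\chi_i\Big[(\partial_tv_i)\circ\psi_i-\operatorname{tr}_{D\psi_i(\Pi)}\big(D^2v_i\circ\psi_i\big)\Big].$$
This function is admissible, and the estimates above give $\|\Theta\|_\alpha\le c\delta+o(1)$. By Proposition 3.2, $\Theta|_L=\mathcal Lu'-f$. Lemma 2.5 therefore gives $\|\mathcal Lu'-f\|\le\frac12$, once $\delta$ and then $T$ are small. A Neumann series completes the proof. $\square$

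## 4 Generating functions

Fix $\chi\in C^\infty_c(M_0)$ with $\chi=1$ on an open neighbourhood $O$ of $L$. Let $\mathcal Z_T$ be the space of time-dependent 1-forms on $M$ of class $C^{1+\alpha}_T$ that are closed on $O$ at each time.

**Proposition 4.1.** *Near $0\in\mathcal Z_T$ there are smooth maps $\eta\mapsto\xi\in C^{1+\alpha}_T(TM)$ and $\eta\mapsto K_0\in C^\alpha_T(M)$, which vanish at $0$ and have the following properties.*

1. *At $\eta=0$ the derivative of $\xi$ is $\eta\mapsto J\eta^\sharp$, and the derivative of $K_0$ is zero.*
2. *The diffeomorphisms $F_t(x)=\exp_x\xi(x,t)$ are symplectic on $O$.*
3. *Suppose that $\eta=\mathrm d_xU$ on a small cylinder over $O$, with $U\in C^{2+\alpha}$. Let $\lambda$ be a local primitive of $-\omega$. Then there is a continuous function $\sigma$ on the cylinder with $\mathrm d_x\sigma=F_t^*\lambda-\lambda$ and*
$$\sigma(x,t_2)-\sigma(x,t_1)=\int_{[F_{t_1}x,\,F_{t_2}x]}\lambda+\int_{t_1}^{t_2}(\partial_tU-K_0)(x,t)\,\mathrm dt+O(|t_2-t_1|^{1+\alpha}).$$

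*Proof.* Let $\xi\in C^{1+\alpha}_T(TM)$ be small. Using a partition of unity, mollify $\xi$ at a parabolic scale proportional to $s\in(0,1]$, with a kernel that is even in $x$ and supported in $\{t>0\}$. Multiply the result by a cutoff in $s$ that is $1$ near $0$ and $0$ near $1$. We obtain fields $\xi_s$ that vanish for $t\le0$, with $\xi_1=0$ and $\xi_s\to\xi$ as $s\to0$.

Let $\mathcal B$ be the Banach algebra of families $a_s(x,t)$ for which $s^{j+2i}|\partial_t^i\nabla^ja_s|$ is bounded for $j+2i\le3$. The usual estimates for mollifiers say that

$$\xi\longmapsto\big(\xi_s,\ \nabla\xi_s,\ s^{-\alpha}\partial_s\xi_s,\ s^{1-\alpha}\partial_t\xi_s\big) \tag{5}$$

is a bounded linear map into tensors of class $\mathcal B$. Composition with a smooth function is a smooth operation on $\mathcal B$. For $\gamma\in\{\alpha,1+\alpha\}$ the map $a\mapsto\int_0^1s^{\gamma-1}a_s\,\mathrm ds$ is bounded from $\mathcal B$ to $C^\gamma$. To see this, split the integral at the parabolic distance between the two points to be compared.

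Put $F^s=\exp\xi_s$, and define a 1-form on space-time by
$$K=\int_0^1\omega\big(\partial_sF^s,\mathrm dF^s\big)\,\mathrm ds=K_1+K_0\,\mathrm dt ,$$
where $K_1$ is the spatial part. The integrand of $K_1$ is $s^\alpha$ times a smooth function of the quantities in (5). The integrand of $K_0$ is $s^{2\alpha-1}$ times such a function, and it is of second order in $\xi$. Hence
$$K_1\in C^{1+\alpha}_T\quad\text{and}\quad K_0\in C^\alpha_T$$
depend smoothly on $\xi$. This is the step at which the loss of derivatives disappears. At $\xi=0$ the derivative of $K_0$ vanishes, and that of $K_1$ is $\xi\mapsto\int_0^1\omega(\partial_s\xi_s,\cdot)\,\mathrm ds=-\omega(\xi,\cdot)$.

By the Inverse Function Theorem we may now define $\xi(\eta)$ by
$$-\omega(\xi,\cdot)+\chi\,\big(K_1(\xi)+\omega(\xi,\cdot)\big)=\eta .$$
Then property 1 holds, and $K_1=\eta$ on $O$.

Let $K^\varepsilon$ be the integral defining $K$, taken over $[\varepsilon,1]$. Cartan's homotopy formula gives
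$$(F^\varepsilon)^*\omega=\omega-\mathrm dK^\varepsilon$$
on space-time. At a fixed time, $F^\varepsilon\to F$ and $K_1^\varepsilon\to K_1$ in $C^1$. So $F_t^*\omega=\omega-\mathrm d_xK_1$, which proves property 2.

Finally, $(F^\varepsilon)^*\lambda-\lambda-K^\varepsilon+\mathrm dU$ is closed, so it has a primitive $\sigma^\varepsilon$ on the cylinder. Its spatial part converges uniformly to $F_t^*\lambda-\lambda$, and $K_0^\varepsilon\to K_0$ uniformly. The curves $t\mapsto F_t^\varepsilon(x)$ are uniformly Hölder with exponent $\frac{1+\alpha}2>\frac12$. Subdividing dyadically and summing the areas of the resulting triangles, we see that the integral of $\lambda$ along such a curve differs from the integral along its chord by $O(|t_2-t_1|^{1+\alpha})$, uniformly in $\varepsilon$. After adding constants, a subsequence of the $\sigma^\varepsilon$ converges to the required $\sigma$. $\square$

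We next arrange that the tangent cones remain unitary images of the models.

**Proposition 4.2.** *Near $0\in\mathcal Z_T\times\mathcal X_T$ there is a smooth map $\Gamma(\eta,u)\in C^{2+\alpha}_T(M)$, with $\Gamma(0,0)=0$ and $D_u\Gamma(0,0)=0$, such that the family $F_t$ generated by $\eta+\mathrm d_x(u+\Gamma)$ satisfies Definition 2.3(1).*

*Proof.* For $p\in E$ let $A=DF_t(p)$, and let $\pi$ be the orthogonal projection onto $(AV_p)^\perp$. Let $\mathbf b(\xi)\in\mathcal Y_T$ be the anti-invariant part of the form
$$h(X,Y)=g(\pi AX,\pi AY),\qquad X,Y\in N_p .$$
It is a smooth function of $\xi$ and $\nabla\xi$, with Hölder coefficients. So $\mathbf b$ is a smooth map, and $\mathbf b(0)=0$.

Its derivative at $0$ in the direction $J\nabla u$ is
$$-\nabla^2u(JX,Y)-\nabla^2u(X,JY)=-2\,b(u)(JX,Y).$$
By Lemma 3.4 and the Implicit Function Theorem we can solve $\mathbf b=0$ for $\Gamma$ in the image of $R_b$. We have $D_u\Gamma(0,0)=0$ because $\mathcal X_T=\ker b$.

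Since $A$ is symplectic, $\pi A$ is a symplectic isomorphism from $N_p$ to $(AV_p\oplus JAV_p)^\perp$. Thus $h=g(H\cdot,\cdot)$ with $H$ positive, symmetric and symplectic, so that $HJH=J$. If $\mathbf b=0$, then $H$ commutes with $J$, which forces $H=1$. So $\pi A$ is unitary, and $A\mathbf T_p=AV_p\oplus\pi A(C_p)$ is a unitary image of $\mathbf T_p$. $\square$

## 5 The Cauchy problem for Lagrangian mean curvature flow

### 5.1 The Cauchy problem. I. Uniqueness

In this subsection the cones need not be stable. We compare the potentials of two flows at an extremal intersection point, as Thomas and Yau [21] do for special Lagrangians. Near their singular sets the two flows need not be graphs over one another, so we double the variables, as in the theory of viscosity solutions [9].

**Lemma 5.1.** *Let $\mathbf C$ be a model and let $\kappa>0$.*

1. *If $\omega(\cdot,a)$ is bounded above on $\mathbf C$, then $\mathbf C+a=\mathbf C$.*
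2. *Suppose that $U\in\mathrm U(m)$ is sufficiently close to $1$, and that $\frac12\omega(v,w)\le\kappa|v-w|^2$ for all $v\in\mathbf C$ and $w\in U\mathbf C$. Then $\arg\det U\le0$.*

*Proof.* Let $q$ be a linear function or a Hermitian form with $q\le0$ and $\Delta q\ge0$ on $\mathbf C'$. By the divergence theorem its integral over the link of $\mathbf C$ is nonnegative, so $q=0$ on $\mathbf C$. Hence $J\nabla q$ is tangent to $\mathbf C'$. The orbits that meet the edge fill a set of dimension at most $l+1<m$, so the flow of $J\nabla q$ preserves $\mathbf C$. This proves part 1.

For part 2 we multiply $U$ by an element of the identity component of the stabilizer of $\mathbf C$, which has determinant $1$. So we may assume that $U=e^{JA}$, with $A$ Hermitian and in a fixed complement of the Lie algebra of the stabilizer. Taking $w=Uv$ gives
$$g(Av,v)\le c|A|^2|v|^2\quad\text{on }\mathbf C .$$
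If part 2 were false, there would be such $A_n\to0$ with $\operatorname{tr}A_n>0$. A limit $A$ of $A_n/|A_n|$ defines a form $q=\frac12g(Av,v)$ as above. Then $JA$ lies in the Lie algebra of the stabilizer, a contradiction. $\square$

**Theorem 5.2.** *Let $L$ be a compact Lagrangian with edge singularities. Two flows starting at $L$, each of class $C^{1+\alpha}$ for some $\alpha>0$, agree as long as both exist.*

*Proof.* Let the flows be $L_t=F_t(L)$ and $\tilde L_t=\tilde F_t(L)$. Since we may restart at the last time up to which they agree, it suffices to prove that they agree for small $t$.

*Step 1. The comparison function.* Cover $L$ by finitely many sets as in Lemma 2.6. On each, choose potentials and lifts of the angle with $\beta=\tilde\beta$ and $\theta=\tilde\theta$ at $t=0$. Fix a small $\delta>0$. For $d(x,x')\le\delta$ and small $t$, write $p=F_tx$ and $q=\tilde F_tx'$, and define
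$$D(x,x',t)=\tilde\beta(x',t)-\beta(x,t)-\int_{[p,q]}\lambda .$$
Changing $\lambda$ by $\mathrm df$ adds $f$ to both potentials. Changing the lift or the constant of integration adds the same function of $t$ to both. So $D$ does not depend on the choices.

At a fixed time, $\mathrm dD$ is the restriction of a smooth 1-form defined near the diagonal of $M\times M$. In normal coordinates this form is

$$-\tfrac12\omega(q-p,\mathrm dp+\mathrm dq)+O(|q-p|^2). \tag{6}$$

At $t=0$, $D$ is the symplectic area enclosed by a loop of length at most $c\,d(x,x')$. So $|D|\le\kappa_0\,d(x,x')^2$ there. Fix $\kappa>\kappa_0$ and put $G=D-\kappa\,d(p,q)^2$.

We make two observations. First, suppose that $p$ and $q$ are regular and close, that their tangent planes are close, and that $G(\cdot,\cdot,t)$ is critical there. Then $p=q$. Indeed, by (6), up to an error $O(|v|^2)$ the vector $v=q-p$ satisfies
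$$-\tfrac12\omega(v,\cdot)+2\kappa g(v,\cdot)=0\ \text{ on }T_pL_t,\qquad-\tfrac12\omega(v,\cdot)-2\kappa g(v,\cdot)=0\ \text{ on }T_q\tilde L_t .$$
When the two Lagrangian planes coincide this linear system is nonsingular, and so it is uniformly nonsingular when they are close.

Second, let $t_n\to0$, and blow up either flow at time $t_n$, at scales tending to zero, about points converging to $x_\infty\in L$. The rescaled maps $F_{t_n}\circ\phi$ converge in $C^1_{\rm loc}$ to a linear map. So a subsequence of the blow-ups converges to a plane or to a translate of $\mathbf T_{x_\infty}$. Up to constants, the rescaled functions $D$ converge to a primitive of the leading term of (6). If the two limits are $\mathbf T$ and $\mathbf T+a$, this primitive satisfies

$$D_\infty(v,v+a)=\omega(v,a)+\text{const}. \tag{7}$$

If both limits are cones with vertex $0$, then $D_\infty(v,w)=\frac12\omega(v,w)+\text{const}$. In particular, blowing up $L$ itself gives $\frac12|\omega(v,w)|\le\kappa_0|v-w|^2$ on each tangent cone of $L$.

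*Step 2. $G\le0$ for small $t$.* Suppose not. Then there are $T_n\to0$ and $\varepsilon_n>0$ such that $G-\varepsilon_nt$ has a positive maximum over $\{t\le T_n\}$. It is attained at some $(x_n,x_n',t_n)$ with $t_n>0$. Since $G\le-(\kappa-\kappa_0)d(x,x')^2$ at $t=0$, we may assume that $x_n$ and $x_n'$ converge to the same point $x_\infty$. Let $p_n,q_n$ be their images.

We claim that, along a subsequence, $p_n=q_n$ and the tangent cones of the two flows at this point differ by unitary maps tending to $1$. If $x_\infty\in L'$, this follows from the first observation. Otherwise put
$$\rho_n=d(p_n,q_n)+d(p_n,E_{t_n})+d(q_n,\tilde E_{t_n})\longrightarrow0 .$$
If $\rho_n=0$ for infinitely many $n$, the claim follows from Definition 2.3(1).

If not, blow up at scale $\rho_n$ about the point of $E_{t_n}$ nearest to $p_n$. The limits are $\mathbf T=\mathbf T_{x_\infty}$ and some $\mathbf T+a$, and the limit $G_\infty$ has a global maximum at the limit $(p_\infty,q_\infty)$ of $(p_n,q_n)$. By (7) and Lemma 5.1(1), $\mathbf T+a=\mathbf T$. Thus, up to a constant,
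$$G_\infty=\tfrac12\omega(v,w)-\kappa|v-w|^2 ,$$
and this is maximal only on the diagonal. So $p_\infty=q_\infty$, and by the choice of $\rho_n$ this point has distance $\frac12$ from the edge. Therefore $p_n$ and $q_n$ are regular, and their tangent planes have the same limit. The first observation proves the claim.

Now fix a large $n$ and blow up at $p_n=q_n$. Maximality in space gives the hypothesis of Lemma 5.1(2) for the two tangent cones. Hence $\tilde\theta(x_n',t_n)\le\theta(x_n,t_n)$.

On the other hand, apply (3) to both flows between the times $t_n-s$ and $t_n$. The three integrals of $\lambda$ combine to the symplectic area of a triangle with sides $O(s^{(1+\alpha)/2})$, and $d(p,q)^2=O(s^{1+\alpha})$. So
$$G(x_n,x_n',t_n-s)=G(x_n,x_n',t_n)-s\,\big(\tilde\theta(x_n',t_n)-\theta(x_n,t_n)\big)+o(s).$$
Maximality in time gives $\tilde\theta(x_n',t_n)-\theta(x_n,t_n)\ge\varepsilon_n>0$. This is a contradiction.

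*Step 3. The flows agree.* Exchanging the flows changes the sign of $D$. So $|D|\le\kappa\,d(p,q)^2$ for small $t$. Suppose that $L_{t_n}$ and $\tilde L_{t_n}$ have Hausdorff distance $d_n>0$ for some $t_n\to0$. Blow up at scale $d_n$ about a point at which this distance is attained.

The two limits are distinct translates of cones, at finite Hausdorff distance. They are therefore translates of the same cone, say $\mathbf T$ and $\mathbf T+a$. In the limit $|D_\infty(v,v+a)|\le\kappa|a|^2$. By (7) and Lemma 5.1(1) the two limits coincide, a contradiction. $\square$

### 5.2 The Cauchy problem. II. Existence

**Theorem 5.3.** *Let $L$ be a compact Lagrangian with stable edge singularities of class $C^{1,\alpha_0}$ in an almost Calabi–Yau manifold. Let $\alpha>0$ be less than $\alpha_0$ and than $\alpha_C$ for every cone $C$ that occurs. Then there are $\tau>0$ and a flow $L_t$, $0\le t\le\tau$, of class $C^{1+\alpha}$ starting at $L$.*

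*Proof.* For $(\eta,u)$ near $0\in\mathcal Z_T\times\mathcal X_T$ put $\hat u=u+\Gamma(\eta,u)$. Let $\xi$, $F$ and $K_0$ be generated by $\eta+\mathrm d_x\hat u$. Let
$$\Theta(x,t,\Pi)=\theta(DF_t(x)\Pi)-\theta(\Pi),$$
regarded as a small real number. This is a smooth function of $(x,\xi,\nabla\xi,\Pi)$, so it depends smoothly on $(\eta,u)$ in the norm $\|\cdot\|_\alpha$. It is admissible by Proposition 4.2.

Its derivative at the origin with respect to $u$ is $\operatorname{tr}_\Pi\nabla^2u+Wu$. Here $W$ is a smooth vector field that comes from $\nabla\Omega$, and it vanishes in the Calabi–Yau case. Fix $T$ as in Theorem 3.5 for this $W$.

We include a parameter $a\in\mathbb R$ for later use. For $h\in C^\alpha_T(L)$ define
$$\mathcal N(a,\eta,h,u)=h+(\partial_t\hat u-K_0)|_L-a\,\Theta|_L\ \in C^\alpha_T(L).$$
By Lemma 2.5 this map is smooth. It vanishes at $(1,0,0,0)$, where its derivative in $u$ is $\mathcal L$. Write $u=w+Rf$ with $w\in\mathcal K=\ker\mathcal L$. The Implicit Function Theorem solves $\mathcal N=0$ near this point by a smooth function $f(a,\eta,h,w)$, and $D_wf(1,0,0,0)=0$.

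It remains to choose $\eta$ and $h$. By Lemma 2.5 the angle of $L$ extends to a $C^{\alpha_0}$ map $\vartheta$ from a neighbourhood of $M_0$ to $\mathbb R/\pi\mathbb Z$, if $M_0$ is small enough. Let $\vartheta_s$ be obtained by mollifying $e^{2i\vartheta}$ at scale $s$ and taking half the argument. Then
$$|\vartheta_s-\vartheta|\le cs^{\alpha_0},\qquad|\partial_s^i\nabla^j\vartheta_s|\le cs^{\alpha_0-i-j}\quad\text{for }i+j\ge1 .$$
The function $u^0=t\,\vartheta_{\sqrt t}$ is defined locally, using a real lift. The expressions $\mathrm d_xu^0$ and $\partial_tu^0-\vartheta$ are defined globally. Extended by zero to $t\le0$, they lie in $C^{1+\alpha_0}$ and $C^{\alpha_0}$ respectively.

Let $\zeta$ be a cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
$$\eta_\tau=\zeta(t/\tau)\,\chi\,\mathrm d_xu^0,\qquad h_\tau=\zeta(t/\tau)\,(\partial_tu^0-\vartheta)|_L .$$
Their norms in $\mathcal Z_T$ and $C^\alpha_T(L)$ are $O(\tau^{(\alpha_0-\alpha)/2})$. So for small $\tau$ we obtain a solution of $\mathcal N(a,a\eta_\tau,ah_\tau,u)=0$ for every $(a,w)$ near $(1,0)$. Denote the corresponding family by $F^{a,w}$.

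For $t\le\tau$ this family is generated locally by $U=au^0+\hat u$. The equation $\mathcal N=0$ reads
$$\partial_tU-K_0=a\,(\vartheta+\Theta|_L)=a\,\theta(x,t)\quad\text{on }L,$$
where $\theta(x,t)$ is the angle of $F^{a,w}_t(L)$ at the image of $x$. Near a point of $L'$, add a primitive of $\lambda|_{L'}$ to the function $\sigma$ of Proposition 4.1(3). The sum satisfies (3) with $a\theta$ in place of $\theta$. By Lemma 2.6 and Proposition 4.2, $t\mapsto F^{a,w}_{t/a}(L)$ is a flow of class $C^{1+\alpha}$. Take $a=1$ and $w=0$. $\square$

All constants in §3, §4 and this proof depend only on the geometry of $M$ near $L$, the cones, the exponents, and the sizes and $C^{1,\alpha_0}$ bounds of a finite family of charts for $L$ and their inverses. The same is therefore true of $\tau$.

Each $L_t$ again satisfies the hypothesis of the theorem. Together with Theorem 5.2 this gives a unique maximal flow.

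### 5.3 The Cauchy problem. III. Regularity of the singular set

The next proof is a variant of Angenent's parameter trick [3]. The parameters are supplied by the freedom in the choice of $F$.

**Theorem 5.4.** *Let $L_t$, $0\le t<T_1$, be a flow with stable edge singularities. Then*
$$\mathcal E=\{(p,t):p\in E_t,\ 0<t<T_1\}$$
*is a smooth submanifold of space-time, transverse to the time slices. The tangent cone of $L_t$ at $p$ depends smoothly on $(p,t)\in\mathcal E$.*

*Proof.* On compact time intervals the $L_t$ have uniformly bounded charts. We may thus restart the flow shortly before any given positive time, with a smaller exponent and a uniform $\tau$. By Theorem 5.2 it suffices to treat the flow constructed in Theorem 5.3, for $0<t<\tau$ and $\tau$ small.

Fix such a $t$, and a point $p\in E$ near which $E$ has dimension $l$. By Theorem 5.2, $F^{a,w}_t(L)=L_{at}$. So
$$\Phi(a,w)=\big(F^{a,w}_t(p),\,at\big)$$
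is a smooth map from a neighbourhood of $(1,0)\in\mathbb R\times\mathcal K$ to space-time, with image in $\mathcal E$. We claim that $D_w\Phi(1,0)$ has rank at least $l$.

Put $\rho=\sqrt t$. Take coordinates at $p$ and a map $\psi$ as in the proof of Theorem 3.5. Let $e\in V_p=\mathbb R^l$ be a unit vector. Let $\zeta$ be a bump function on space-time that is supported in the open unit cylinder and equals $1$ near the origin. Define
$$w_0(x,t')=\rho^{1+\alpha}\,\zeta\Big(\frac x\rho,\frac{t'-t}{\rho^2}\Big)\,\omega_p(x,e).$$
Then $\|w_0\|_{C^{2+\alpha}_T}\le c$ and $J\nabla w_0(p,t)=\rho^{1+\alpha}e$.

The function $w_0$ vanishes on $\mathbf C$, so it solves the homogeneous equation of Proposition 3.2. Moreover $D^2w_0|_{\mathbb C^k}=0$ on the edge. On the support of $w_0$, after rescaling by $\rho$, the map $\psi$ is within $c\rho^{\alpha_0}$ of the identity in $C^{1,\alpha_0}$. The comparison with the model made in the proof of Theorem 3.5 therefore gives $\|b(w_0)\|\le c\rho^{\alpha_0}$, and then $\|\mathcal Lw_1\|\le c\rho^{\alpha_0}$ for $w_1=w_0-R_bb(w_0)$. Thus $w=w_1-R\mathcal Lw_1$ lies in $\mathcal K$, and $\|w-w_0\|\le c\rho^{\alpha_0}$.

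As $\tau\to0$, the derivative of $\xi$ with respect to $w$ converges to $w\mapsto J\nabla w$ in the operator norm from $\mathcal K$ to $C^{1+\alpha}_T$. An element of $C^{1+\alpha}_T$ is bounded at time $t$ by $\rho^{1+\alpha}$ times its norm. Hence
$$D_w\Phi(1,0)\,w=\rho^{1+\alpha}\big(e+o(1),\,0\big)\qquad\text{as }\tau\to0,$$
uniformly in $p$, $t$ and $e$. Letting $e$ run through an orthonormal basis of $V_p$ proves the claim.

The derivative of $\Phi$ in $a$ has time component $t\ne0$. So $\Phi$ restricts to an immersion on an $(l+1)$-dimensional affine subspace through $(1,0)$, and this immersion is transverse to the time slices. Its image lies in $\mathcal E$, which is a topological manifold of dimension $l+1$ near $\Phi(1,0)$. By invariance of domain the image contains a neighbourhood of $\Phi(1,0)$ in $\mathcal E$. This proves the first statement.

The tangent cone at $\Phi(a,w)$ is $DF^{a,w}_t(p)\mathbf T_p$, and the linear map $DF^{a,w}_t(p)$ is smooth in $(a,w)$. This proves the second. $\square$

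Applied to a static flow, the theorem shows that a compact special Lagrangian with stable edge singularities of class $C^{1,\alpha}$ has a smooth singular set.

### 5.4 The Cauchy problem. IV. Unstable cones

**Theorem 5.5.** *Let $C\subset\mathbb C^k$ be a regular special Lagrangian cone that is not stable. For every sufficiently small $\alpha>0$ there are $\alpha_0>\alpha$ and a Lagrangian germ at $0\in\mathbb C^k$ of class $C^{1,\alpha_0}$, with an isolated singularity modelled on $C$, from which no flow of class $C^{1+\alpha}$ starts, even locally.*

*Proof.* Choose a harmonic function $r^\nu\varphi$ with $0<\nu\le2$, such that $\varphi$ has unit norm in $L^2(\Sigma)$ and is orthogonal to the restrictions of all affine functions and Hermitian forms. Let $\alpha<\min\{\nu,1\}/2$, and put
$$\sigma=\alpha/10,\qquad\alpha_0=(1+\sigma)\alpha,\qquad\gamma=2\alpha-4\sigma .$$
Use a dilation-equivariant Lagrangian neighbourhood of $C'$ [13, §4], and let the germ be the graph of $\mathrm d(r^{2+\alpha_0}\varphi)$. Suppose that a flow of class $C^{1+\alpha}$ starts there.

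Put $\rho=(r^2+t)^{1/2}$ and $r_1(t)=t^{1/2+\sigma}$. We work in the region $r_1(t)\le r\le r_0$, $0\le t\le t_0$, with $r_0$ and $t_0$ small. There $r\ge\rho^{1+2\sigma}/c$. The flow differs from $C$ by $O(\rho^{1+\alpha})$ in position and by $O(\rho^\alpha)$ in first derivatives. So, by Lemma 2.6, $L_t$ is the graph of an exact form $\mathrm dw$ with
$$r^{-1}|\nabla w|+|\nabla^2w|\le c\rho^{\gamma/2},\qquad\partial_tw=\Delta w+O(\rho^\gamma).$$
Therefore $f(r,t)=\int_\Sigma w\varphi$ satisfies $f(r,0)=r^{2+\alpha_0}$ and $\mathcal Hf=O(\rho^\gamma)$, where
$$\mathcal H=\partial_t-\partial_r^2-\frac{k-1}r\partial_r+\frac{\nu(\nu+k-2)}{r^2}.$$

In this region $L_t$ also lies within $cr^{1+\alpha}$ of its tangent cone $a_t+U_tC$ at the singular point. Here $|a_t|\le ct^{(1+\alpha)/2}$, and $U_t$ can be chosen unitary with $|U_t-1|\le ct^{\alpha/2}$. Up to an error $O(r\rho^\gamma)$, this cone is the graph of the differential of a linear function plus a Hermitian form. By the choice of $\varphi$,

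$$|f|\le c\,(r^{2+\alpha}+r^2\rho^\gamma). \tag{8}$$

Let $f_0$ be $r^\nu$ times the radial heat evolution of $r^{2+\alpha_0-\nu}$ in dimension $k+2\nu$. Then $\mathcal Hf_0=0$, $f_0(r,0)=f(r,0)$, and $f_0$ is comparable to $r^\nu\rho^{2+\alpha_0-\nu}$. On a curve $r=\Lambda r_1(t)$, with $\Lambda\ge1$ fixed, $f_0$ is comparable for small $t$ to $\Lambda^\nu t^{\beta}$, where $\beta=1+\alpha_0/2+\sigma\nu$. Our choice of exponents gives
$$\beta<(\tfrac12+\sigma)(2+\alpha)\qquad\text{and}\qquad\beta<1+\gamma/2 .$$
So (8) shows that $f/f_0\to0$ along this curve as $t\to0$.

Define $\beta'>0$ by $t^{\beta'}r_1^{2-k-\nu}=t^\beta$. For large $A$ the function
$$B=(r^2+At)^{1+\gamma/2}+r^\nu\big(r^2+(4\nu+2k)t\big)+t^{\beta'}r^{2-k-\nu}$$
satisfies $\mathcal HB\ge\rho^\gamma$. We have $|f-f_0|\le cB$ on $r=r_1(t)$, on $r=r_0$, and at $t=0$. By the maximum principle $|f-f_0|\le cB$ on the whole region, after increasing $c$.

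Divide this inequality by $f_0$ on $r=\Lambda r_1(t)$ and let $t\to0$. The first two terms of $B$ contribute nothing, because $\beta<1+\gamma/2$ and $\alpha_0<\nu$. We obtain $1\le c\Lambda^{2-k-2\nu}$ with $c$ independent of $\Lambda$. This is false for large $\Lambda$. $\square$

Cutting off the potential $r^{2+\alpha_0}\varphi$ and inserting it into the compact example of §2 shows that Theorem 5.3 fails for every cone that is not stable.
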